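\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\ep}{\varepsilon}
\newcommand{\logeps}{|\log\ep|}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\calA}{\mathcal A}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Many vortex sheets in higher dimensions]{The Ginzburg-Landau Energy of Many Vortex Sheets in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $\Gamma$-limit of the Ginzburg-Landau energy in every dimension $n\ge4$ when the number of vortex sheets is unbounded. The limiting vorticity is then a diffuse $2$-form $J$. We show that its cost is given by the mass norm, as conjectured by Baldo, Jerrard, Orlandi and Soner. This follows from a finer result: a symmetric tensor $S$ arises as the concentrated part of $du\otimes du$, along a sequence with vorticity $J$, if and only if the Hermitian matrix $S+iJ$ is nonnegative. The method applies as long as the distance between sheets is much larger than the core size. As an application, we find the ground state energy on high powers of a line bundle, and that of a superconductor in a variable applied field throughout the intermediate range of fields.
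\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^n$, $n\ge3$, be a bounded Lipschitz domain. For small $\ep>0$ and $u\in H^1(\Om;\C)$, consider the Ginzburg-Landau energy
\[
E_\ep(u):=\int_\Om \frac12|du|^2+\frac{W(u)}{\ep^2}.
\]
The potential $W$ is continuous, vanishes on the unit circle, and satisfies $W(u)\ge c(1-|u|)^2$ for some $c>0$. The model case is $W=\frac14(1-|u|^2)^2$. Writing $(a,b):=\Re(\bar ab)$, the \emph{momentum} and \emph{vorticity} of $u$ are
\[
ju:=(iu,du),\qquad Ju:=\tfrac12\,d(ju).
\]

When $E_\ep(u_\ep)=O(\logeps)$, the vorticity concentrates on a surface of codimension two, and the leading cost is $\pi\logeps$ times its area \cite{JSo,ABO}. Our goal is to find the limiting energy when $E_\ep(u_\ep)$ is of order $g_\ep\gg\logeps$, so that there may be unboundedly many vortex sheets. This was done by Jerrard and Soner \cite{JSo2} for $n=2$, and by Baldo, Jerrard, Orlandi and Soner \cite{BJOS} for $n=3$. In both cases the limit is the kinetic energy of the limiting momentum plus the total variation of the limiting vorticity.

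For $n\ge4$, sheets with different tangent planes can cross, and the limiting $2$-form need not be simple. Its total variation then depends on a choice of norm. In a suitable orthonormal basis, any $2$-covector has the form
\begin{equation}\label{normalform}
J=\sum_i\mu_i\,dx^{2i-1}\wedge dx^{2i},\qquad \mu_i\ge0 .
\end{equation}
Its \emph{comass} is $\max\mu_i$, its Euclidean norm is $(\sum\mu_i^2)^{1/2}$, and its \emph{mass} is $\sum\mu_i$; see \cite[1.8.1]{Fed}. The three agree when $n\le3$. In \cite{BJOS}, a lower bound involving the comass is proved in all dimensions; see also \cite{SSprod}. Remark 8 of \cite{BJOS} leaves both the sharp lower bound and the upper bound open for $n\ge4$, and conjectures that the correct norm is the mass. We know of no later progress on this question. Here we prove the conjecture.

\subsection{The limiting energy}

We identify a $2$-covector with the skew matrix $J_{kl}=J(e_k,e_l)$, and set $[J]:=(J^TJ)^{1/2}$. The mass of $J$ is $\frac12\tr[J]$. If $J$ is a measure with values in $2$-covectors, then $[J]$ is defined by homogeneity, and
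\[
\|J\|:=\tfrac12\int d\,\tr[J]
\]
is its total variation in the mass norm.

As in \cite{BJOS}, we distinguish three regimes. Each has its own class of pairs $(J,v)$, where $J$ is a measure-valued $2$-form of finite mass and $v$ is a $1$-form in $L^2(\Om)$:
\begin{align*}
&(S_1)\quad \logeps\ll g_\ep\ll\logeps^2, &&\calA_1:=\{J\text{ is exact},\ dv=0\},\\
&(S_2)\quad g_\ep=\logeps^2, &&\calA_2:=\{2J=dv\},\\
&(S_3)\quad \logeps^2\ll g_\ep\ll\ep^{-2}, &&\calA_3:=\{J=0\}.
\end{align*}
Exact means that $J=d\omega$ for some measure-valued $1$-form $\omega$. We write $u_\ep\to(J,v)$ if
\begin{equation}\label{conv}
\frac{ju_\ep}{|u_\ep|\sqrt{g_\ep}}\wto v\ \text{ in }L^2,\qquad
\frac{\logeps}{g_\ep}Ju_\ep\to J\ \text{ in }W^{-1,p}\text{ for all }p<\frac n{n-1}.
\end{equation}
The second condition is omitted in regime $(S_3)$, and quotients by $|u|$ are taken to be $0$ where $u=0$. For all $n\ge3$, a sequence with $E_\ep(u_\ep)\le Cg_\ep$ has a subsequence that converges in this sense to a pair in $\calA_k$ \cite[Remark 6 and Section 2]{BJOS}.

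\begin{theorem}\label{T1}
Assume $(S_k)$ for some $k\in\{1,2,3\}$, and let $(J,v)\in\calA_k$.

(a) If $u_\ep\to(J,v)$, then
\begin{equation}\label{liminf}
\liminf_{\ep\to0}\frac{E_\ep(u_\ep)}{g_\ep}\ \ge\ \|J\|+\frac12\|v\|_{L^2}^2 .
\end{equation}

(b) There exist $u_\ep\to(J,v)$ with $|u_\ep|\le1$ and $E_\ep(u_\ep)/g_\ep\to\|J\|+\frac12\|v\|_{L^2}^2$.

(c) Let $k\in\{1,2\}$, and let $S$ be a finite measure with values in symmetric matrices. There exist $u_\ep\to(J,v)$ with $E_\ep(u_\ep)\le Cg_\ep$ and
\begin{equation}\label{stressconv}
g_\ep^{-1}\big((\partial_lu_\ep,\partial_mu_\ep)\big)_{l,m}\wto v\otimes v+S\quad\text{as measures in }\Om
\end{equation}
if and only if $S+iJ\ge0$. Every sequence as in (b) satisfies \eqref{stressconv} with $S=[J]$.
\end{theorem}

For $n=3$, parts (a) and (b) are Theorem 2 of \cite{BJOS}. For $n\ge4$ they settle the conjecture.

Our estimates are not restricted to $O(\logeps)$ sheets. They hold for a vortex density $N=N_\ep$ anywhere in the range
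\begin{equation}\label{scaling}
1\ll N\ll\ep^{-2},\qquad\text{and we then write}\quad \La=\La_\ep:=\log\frac1{\ep\sqrt N}\to\infty .
\end{equation}

To state the second result, let $M$ be a closed Riemannian manifold of dimension $n\ge3$. Let $\mathcal L\to M$ be a Hermitian line bundle with a unitary connection, locally $d-iA$, and with curvature $B=dA$. Assuming that $W$ depends only on $|u|$, define
\[
m_\ep:=\inf\Big\{\int_M\frac12|\nabla u|^2+\frac{W(u)}{\ep^2}\ :\ u\text{ is an $H^1$ section of }\mathcal L^{\otimes N}\Big\}.
\]

\begin{theorem}\label{T2}
Let $N$ be integers satisfying \eqref{scaling}, with $N/\La\to\lambda\in[0,\infty]$. Then
\begin{equation}\label{bundle}
\lim_{\ep\to0}\frac{m_\ep}{N\La}=\frac12\inf_w\Big(\|B+dw\|+\lambda\|w\|_{L^2}^2\Big),
\end{equation}
where $w$ ranges over smooth $1$-forms. For $\lambda=\infty$ the right-hand side means $\frac12\|B\|$.
\end{theorem}

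For $\lambda=0$, the limit is $\pi$ times the least mass in the \emph{real} cohomology class $c_1(\mathcal L)$. For a fixed bundle one finds instead the least mass of an integral cycle; see \cite{CDO}.

We also obtain the ground state energy of a superconductor.

\begin{corollary}\label{C1}
Let $B=dA_0$, with $A_0$ a smooth $1$-form on $\R^n$, and let $\logeps\ll N\ll\ep^{-2}$. Then
\[
\inf_{u,A}\int_\Om\frac12|du-iAu|^2+\frac{W(u)}{\ep^2}+\frac12|dA-NB|^2=\frac{N\La}2\big(\|B\|+o(1)\big).
\]
Here $u\in H^1(\Om;\C)$, the form $A$ is smooth on $\bar\Om$, and $\|B\|$ is the mass of $B$ in $\Om$.
\end{corollary}

For a constant field, this formula is due to Sandier and Serfaty \cite{SSmixed} in the plane, and to Kachmar \cite{Kach} for $n=3$.

\subsection{Some definitions and notation}

Assume \eqref{scaling}. Given smooth $1$-forms $A_\ep$ on $\Om$ and maps $u_\ep\in H^1_{loc}(\Om;\C)$, we write $D:=d-iA_\ep$ and
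\[
e_\ep:=\frac12|Du_\ep|^2+\frac{W(u_\ep)}{\ep^2},\qquad
j_\ep:=(iu_\ep,Du_\ep),\qquad y_\ep:=\frac{j_\ep}{|u_\ep|}.
\]
The normalized vorticity and stress are
\[
J_\ep:=\frac1{2N}\,d(j_\ep+A_\ep),\qquad (T_\ep)_{kl}:=\frac{(D_ku_\ep,D_lu_\ep)}{N\La}.
\]
For every vector $X$, both $|y_\ep(X)|$ and $\big|\partial_X|u_\ep|\big|$ are at most $|D_Xu_\ep|$ almost everywhere. Constants denoted by $C$ or $c$ never depend on $\ep$.

\subsection{Asymptotic behavior of stress and vorticity}

All the results above are deduced from the following theorem and its proof.

\begin{theorem}\label{main}
Assume \eqref{scaling}.

(a) Suppose that
\begin{equation}\label{bounds}
\int_\Om e_\ep\le CN\La,\qquad \|dA_\ep\|_{L^2(\Om)}\le CN .
\end{equation}
Then, along a subsequence,
\[
\frac{y_\ep}{\sqrt{N\La}}\wto v\text{ in }L^2,\qquad J_\ep\to J\text{ in }\mathcal D',\qquad T_\ep\wto v\otimes v+S\text{ as measures}.
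\]
Here $J$ and $S$ are finite measures on $\Om$, and
\begin{equation}\label{key}
S+iJ\ge0 .
\end{equation}
Consequently, along this subsequence,
\begin{equation}\label{lower}
\liminf_{\ep\to0}\frac1{N\La}\int_\Om e_\ep\ \ge\ \|J\|+\frac12\|v\|_{L^2}^2 .
\end{equation}

(b) Conversely, suppose that the $A_\ep$ are smooth in a fixed neighborhood of $\bar\Om$, and that $dA_\ep/2N\to J$ uniformly there. Let $S$ be a continuous field of symmetric matrices on $\bar\Om$ satisfying \eqref{key}. Then there exist $u_\ep\in H^1(\Om;\C)$ with $|u_\ep|\le1$, such that
\begin{gather}
\int_\Om\phi\,T_\ep\to\int_\Om\phi\,S\quad\text{for all }\phi\in C(\bar\Om),\qquad
\int_\Om\frac{W(u_\ep)}{\ep^2}=o(N\La),\label{upper1}\\
\|Du_\ep\|_{L^{3/2}}=o\big(\min\{N,\sqrt{N\La}\}\big).\label{upper2}
\end{gather}

(c) If equality holds in \eqref{lower}, then $S=[J]$.
\end{theorem}

\subsection{Outline of the paper}

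\emph{The lower bound.} The plan resembles one in the work of Contreras and Jerrard \cite{CJ} on nearly parallel filaments in $\R^3$. They split the energy into a horizontal part and the part $|\partial_zu|^2$. The first is estimated sharply, plane by plane. The second, which a single slicing would discard, is kept and given its own sharp bound.

We use a similar splitting for sheets that are far from parallel. The estimate on a family of planes should use only the two derivatives tangent to those planes. The other $n-2$ derivatives are kept and sliced in turn. In the basis \eqref{normalform}, the $i$-th family of planes contributes $\mu_i$, and the contributions add up to the mass.

The planar estimate is proved in Section \ref{S3}, and it yields \eqref{key} in Section \ref{S4}. For $A_\ep=0$ and $N=O(\logeps)$, the weaker inequality $v\otimes v+S+iJ\ge0$ is a restatement of the product estimate of Sandier and Serfaty \cite{SSprod}. We give a direct proof of \eqref{key} that covers the whole range \eqref{scaling}. It averages the squared circulation over loops, in the manner of the decomposition of the Coulomb energy by Fefferman and de la Llave \cite{FL}.

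\emph{The upper bound.} For $n=3$, the recovery sequence of \cite{BJOS} is built from polygonal vortex lines. In Section \ref{S5} we do not prescribe the sheets at all. We superpose wave packets of width $N^{-1/2}$ with independent Gaussian coefficients, and project the result onto the unit circle. The expected energy is then $\La/2$ times the magnetic kinetic energy of one packet. The least possible value of the latter is the lowest Landau level, which is the mass norm of the field.

This construction combines several known ideas. Gaussian packets are the usual trial states for magnetic Laplacians \cite{HM}. Donaldson \cite{Don} used sums of them to produce submanifolds of codimension two, and zeros of Gaussian sections were studied by Shiffman and Zelditch \cite{SZ}. Averaging over singular projections goes back to Hardt, Kinderlehrer and Lin \cite{HKL}. Condition \eqref{key} has the form of the Robertson--Schr\"odinger uncertainty relation.

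Sections \ref{S6} and \ref{S7} contain the proofs of Theorems \ref{T1} and \ref{T2}.

\section{Preliminaries}

Let $S$ be a real symmetric matrix and $J$ a real skew matrix. Testing with $X+iY$ shows that $S+iJ\ge0$ if and only if
\begin{equation}\label{XY}
S(X,X)+S(Y,Y)\ge2J(X,Y)\qquad\text{for all }X,Y\in\R^n .
\end{equation}
In particular, this condition does not depend on a metric or a choice of basis. By complex conjugation, it is equivalent to $S-iJ\ge0$.

\begin{lemma}\label{L.alg}
We have $[J]+iJ\ge0$. If $S+iJ\ge0$, then $\tr S\ge\tr[J]$, with equality only for $S=[J]$.
\end{lemma}

\begin{proof}
The matrix $iJ$ is Hermitian, and its absolute value is $[J]$. This gives the first claim.

Let $(Z_m)$ be an orthonormal basis of $\C^n$ with $iJZ_m=\nu_mZ_m$. Since $S\pm iJ\ge0$, we have $\bar Z_m^TSZ_m\ge|\nu_m|$. Summing over $m$ gives $\tr S\ge\tr[J]$. If equality holds, then each $Z_m$ is a null vector of one of the nonnegative matrices $S\pm iJ$, and $SZ_m=|\nu_m|Z_m$. Hence $S=[J]$.
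\end{proof}

The lemma extends to measures, by applying it to the densities of $S$ and $J$ with respect to a common positive measure.

\begin{lemma}\label{L.smooth}
Let $(J,v)\in\calA_k$ with $k\in\{1,2\}$, and let $S$ be a finite measure with $S+iJ\ge0$. There exist $\omega_\delta$, $J_\delta=d\omega_\delta$, $v_\delta$ and $S_\delta$, smooth near $\bar\Om$, with the following properties. Near $\bar\Om$ we have $S_\delta+iJ_\delta\ge0$, together with $dv_\delta=0$ if $k=1$ and $dv_\delta=2J_\delta$ if $k=2$. As $\delta\to0$,
\begin{gather*}
v_\delta\to v\text{ in }L^2,\qquad J_\delta\to J\text{ in }W^{-1,p}\text{ for }p<\tfrac n{n-1},\\
S_\delta\wto S,\qquad\int_\Om\tr S_\delta\to\tr S(\Om).
\end{gather*}
\end{lemma}

\begin{proof}
Write $J=d\omega$, with $\omega=v/2$ if $k=2$. Since $\Om$ is Lipschitz, there is a smooth compactly supported vector field $V$ such that $\Phi_\delta=\mathrm{id}+\delta V$ maps $\bar\Om$ into $\Om$ for small $\delta>0$. It is obtained by gluing the inward directions of the boundary charts; see \cite{HMT}.

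Pull back $\omega$, $J$, $v$ and $S$ by $\Phi_\delta$. The results are defined near $\bar\Om$. Then mollify all of them with the same nonnegative kernel, at a sufficiently small scale. Both operations commute with $d$ and preserve \eqref{XY}.

Because $\Phi_\delta\to\mathrm{id}$ smoothly, we get $v_\delta\to v$ in $L^2$, convergence of $J_\delta$ and $S_\delta$ as distributions, and $\limsup\int_\Om\tr S_\delta\le\tr S(\Om)$. The claims about $S_\delta$ follow by lower semicontinuity. Finally, the $J_\delta$ are bounded as measures, and bounded sets of measures are precompact in $W^{-1,p}$ for $p<\frac n{n-1}$.
\end{proof}

\section{Lower bounds for the $2d$ energy}\label{S3}

In this section we assume \eqref{scaling} and \eqref{bounds}, and we fix $X,Y\in\R^n$. Constants may depend on these vectors. For $x\in\R^n$ and $r>0$, consider the loop
\[
\gamma(\theta)=x+r(X\cos\theta+Y\sin\theta),\qquad 0\le\theta\le2\pi .
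\]
We write $\oint_{x,r}f$ for the integral of a $1$-form $f$ along $\gamma$, and define
\[
I(x,r):=\oint_{x,r}(y_\ep+A_\ep).
\]
For each $r$ and almost every $x$ such that the loop lies in $\Om$, the function $u_\ep\circ\gamma$ is in $H^1$ and obeys the chain rule. This follows from smooth approximation and Fubini's theorem. We consider only such loops.

\subsection{The circulation around one loop}

An integer $d$ satisfies $d^2\ge d$. The next lemma is an approximate form of this inequality for $I/2\pi$.

\begin{lemma}\label{L.loop}
If $r\ge\ep$, then
\[
I(x,r)^2\ \ge\ 2\pi I(x,r)-C\ep\int_0^{2\pi}e_\ep(\gamma(\theta))\,r\,d\theta .
\]
\end{lemma}

\begin{proof}
Every real number $I$ satisfies $I^2\ge2\pi I-2\pi\dist(I,2\pi\mathbb Z)$. Indeed, this is clear outside $(0,2\pi)$, and inside we have $I(2\pi-I)\le2\pi\min\{I,2\pi-I\}$. So it suffices to prove
\begin{equation}\label{dist}
\dist(I,2\pi\mathbb Z)\le C\ep\int_0^{2\pi}e_\ep(\gamma)\,r\,d\theta .
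\end{equation}
Let $\rho=|u_\ep|$. The assumption on $W$ gives
\begin{equation}\label{AMGM}
|1-\rho|\,|Du_\ep|\le C\ep\,e_\ep .
\end{equation}

Suppose that $\rho\ge\frac12$ on the loop. Then $y_\ep/\rho+A_\ep$ is the differential of the phase of $u_\ep$, so its integral lies in $2\pi\mathbb Z$. Also $|y_\ep/\rho-y_\ep|\le2|1-\rho|\,|Du_\ep|$. Hence \eqref{dist} follows from \eqref{AMGM}.

Suppose instead that $\rho<\frac12$ somewhere on the loop. If $\rho\le\frac34$ on the whole loop, then $\int e_\ep\,r\,d\theta\ge cr/\ep^2\ge c/\ep$. If not, then $\rho\circ\gamma$ crosses the interval $[\frac12,\frac34]$, and \eqref{AMGM} gives
\[
\int e_\ep\,r\,d\theta\ge\frac c\ep\int|1-\rho|\,|\partial_\theta(\rho\circ\gamma)|\,d\theta\ge\frac c\ep .
\]
Since $\dist(I,2\pi\mathbb Z)\le\pi$, we obtain \eqref{dist} in both cases.
\end{proof}

\subsection{Averaging over loops}

The next estimate involves only the components of $f$ tangent to the planes of the loops.

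\begin{lemma}\label{L.planch}
For every $1$-form $f\in L^2(\R^n)$,
\[
\int_0^\infty\!\!\int_{\R^n}\Big(\oint_{x,r}f\Big)^2dx\,\frac{dr}{r^3}\ \le\ 2\pi^2\int_{\R^n}f(X)^2+f(Y)^2 .
\]
\end{lemma}

\begin{proof}
Write $(\xi\cdot X,\xi\cdot Y)=\kappa(\cos\alpha,\sin\alpha)$ with $\kappa\ge0$. The Fourier transform of $x\mapsto\oint_{x,r}f$ at $\xi$ is
\begin{multline*}
r\int_0^{2\pi}e^{ir\kappa\cos(\theta-\alpha)}\big(\hat f(Y)\cos\theta-\hat f(X)\sin\theta\big)\,d\theta\\
=2\pi i\,r\,\mathsf J_1(r\kappa)\big(\hat f(Y)\cos\alpha-\hat f(X)\sin\alpha\big),
\end{multline*}
where $\mathsf J_1$ is the Bessel function of order one. Since $\int_0^\infty\mathsf J_1(t)^2\,dt/t=\frac12$, the conclusion follows from Plancherel's theorem.
\end{proof}

\begin{proposition}\label{P.planar}
Let $\chi\in C_c^\infty(\Om)$, and let $v\in L^2(\Om)$ be any fixed $1$-form. Put $f_\ep:=\chi\big(y_\ep/\sqrt{N\La}-v\big)$. Then
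\begin{equation}\label{planar}
2\big\langle J_\ep(X,Y),\chi^2\big\rangle\ \le\ \int f_\ep(X)^2+f_\ep(Y)^2+o(1)\qquad\text{as }\ep\to0 .
\end{equation}
\end{proposition}

\begin{proof}
Set $r_1=\ep\La$ and $r_2=N^{-1/2}$, so that $\log(r_2/r_1)=\La-\log\La$. We will integrate Lemma \ref{L.loop} against $\chi(x)^2\,dx\,dr/r^3$, over $r_1<r<r_2$. For small $\ep$ all the loops involved lie in $\Om$. The error term in the lemma contributes at most
\begin{equation}\label{err}
C\frac\ep{r_1}\int_\Om e_\ep\le CN=o(N\La).
\end{equation}

\textbf{Step 1: the linear term.} By Stokes' theorem,
\[
\int\chi^2I(x,r)\,dx=\pi r^2\big\langle d(y_\ep+A_\ep)(X,Y),\chi_r\big\rangle,
\]
where $\chi_r(x)$ is the average of $\chi^2(x-r(t_1X+t_2Y))$ over the disc $t_1^2+t_2^2<1$. We have $\|\chi_r-\chi^2\|_{C^1}\le Cr$. Moreover, \eqref{bounds} and \eqref{AMGM} give
\begin{equation}\label{jy}
\|y_\ep\|_{L^2}\le C\sqrt{N\La},\qquad\|j_\ep-y_\ep\|_{L^1}\le C\ep N\La .
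\end{equation}
Therefore
\[
\int\chi^2I\,dx=2\pi r^2N\big\langle J_\ep(X,Y),\chi^2\big\rangle+O\big(r^3(\sqrt{N\La}+N)+r^2\ep N\La\big).
\]
Since $r_2\to0$ and $\ep\La\to0$, it follows that
\begin{equation}\label{linear}
2\pi\int_{r_1}^{r_2}\!\!\int\chi^2I\,dx\,\frac{dr}{r^3}=4\pi^2N(\La-\log\La)\big\langle J_\ep(X,Y),\chi^2\big\rangle+o(N\La).
\end{equation}

\textbf{Step 2: the quadratic term.} We decompose
\[
\chi(x)I(x,r)=\sqrt{N\La}\oint_{x,r}f_\ep+\sqrt{N\La}\oint_{x,r}\chi v+\oint_{x,r}(\chi(x)-\chi)y_\ep+\chi(x)\oint_{x,r}A_\ep .
\]
We claim that the last three terms are $o(\sqrt{N\La})$ in the norm of $L^2(dx\,dr/r^3)$, taken over $r<r_2$.

For the second term, Lemma \ref{L.planch} shows that $\oint\chi v$ is a fixed element of that space over $r<\infty$. Its norm over $r<r_2$ therefore tends to $0$. For fixed $r$, the third term has $L^2(dx)$ norm at most $Cr^2\|y_\ep\|_{L^2}$, so its full norm is at most $Cr_2\sqrt{N\La}$. By Stokes' theorem, the fourth term has $L^2(dx)$ norm at most $Cr^2\|dA_\ep\|_{L^2}$, so its full norm is at most $Cr_2N=C\sqrt N$. This proves the claim.

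The forms $f_\ep$ are bounded in $L^2$. Applying Lemma \ref{L.planch} to the first term, we obtain
\begin{equation}\label{quadratic}
\int_{r_1}^{r_2}\!\!\int\chi^2I^2\,dx\,\frac{dr}{r^3}\le2\pi^2N\La\Big(\int f_\ep(X)^2+f_\ep(Y)^2+o(1)\Big).
\end{equation}
Now \eqref{planar} follows from Lemma \ref{L.loop}, \eqref{err}, \eqref{linear} and \eqref{quadratic}.
\end{proof}

\section{Compactness and lower bound}\label{S4}

\begin{proof}[Proof of parts (a) and (c) of Theorem \ref{main}]
By \eqref{bounds}, we may pass to a subsequence along which $y_\ep/\sqrt{N\La}\wto v$ and $T_\ep\wto v\otimes v+S$. Here $S$ is a finite measure.

Apply \eqref{planar} to the pairs $(X,Y)$ and $(Y,X)$. This shows that $\langle J_\ep,\chi^2\rangle$ is bounded for every $\chi\in C_c^\infty(\Om)$. Every test function is a difference of two such squares, since $4\phi=(\phi+\chi_0)^2-(\phi-\chi_0)^2$ if $\chi_0=1$ near the support of $\phi$. Thus $(J_\ep)$ is bounded in $\mathcal D'(\Om)$, and a further subsequence converges to some $J$.

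Now use \eqref{planar} with the weak limit $v$. Since $y_\ep(X)^2\le N\La\,T_\ep(X,X)$, expanding the square gives
\[
\limsup_{\ep\to0}\int f_\ep(X)^2\le\int\chi^2\,dS(X,X),
\]
and likewise for $Y$. So the distribution $S(X,X)+S(Y,Y)-2J(X,Y)$ is nonnegative on squares of test functions. A nonnegative test function $\phi$ is the limit of the squares $(\chi_0\sqrt{\phi+\delta})^2$ as $\delta\to0$. Hence this distribution is a nonnegative measure, for all $X$ and $Y$. It follows that $J$ is a finite measure and that \eqref{key} holds.

Finally, Lemma \ref{L.alg} gives
\[
\liminf_{\ep\to0}\frac1{N\La}\int_\Om e_\ep\ \ge\ \frac12\|v\|_{L^2}^2+\frac12\tr S(\Om)\ \ge\ \frac12\|v\|_{L^2}^2+\|J\| .
\]
If equality holds throughout, then $\tr S=\tr[J]$ as measures, and the same lemma implies $S=[J]$.
\end{proof}

\section{Upper bound}\label{S5}

In this section we prove part (b) of Theorem \ref{main}. We write
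\[
\eta:=\ep\sqrt N=e^{-\La}.
\]
Hermitian products $\langle\cdot,\cdot\rangle$ are linear in the first argument.

\subsection{Random trial maps}

Let $\mathcal H$ be a separable complex Hilbert space with an orthonormal basis $(h_m)$. Suppose that $\Psi=\Psi_\ep\in C^1(\bar\Om;\mathcal H)$ satisfies
\begin{equation}\label{Psi}
\|\Psi(x)\|=1,\qquad\|D\Psi(x)\|\le C\sqrt N\qquad\text{for all }x .
\end{equation}
Let $(\xi_m)$ be independent standard complex Gaussians, with density $\pi^{-1}e^{-|\xi|^2}$. Define
\begin{equation}\label{random}
s:=\sum_m\xi_m\langle\Psi,h_m\rangle,\qquad u_\ep:=\frac s{\max\{|s|,\eta\}} .
\end{equation}
The series converges in mean square with values in $H^1(\Om)$. So almost surely $u_\ep\in H^1(\Om;\C)$ and $|u_\ep|\le1$. For almost every $x$, the vector $(s(x),Ds(x))$ is complex Gaussian, and its covariance is the Gram matrix of $(\Psi(x),D\Psi(x))$. The chain rule gives
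\begin{equation}\label{chain}
Du_\ep=iu_\ep\Im\frac{Ds}s\ \text{ where }|s|>\eta,\qquad|Du_\ep|\le\frac{|Ds|}{\max\{|s|,\eta\}}\ \text{ a.e.}
\end{equation}

\begin{lemma}\label{L.mean}
Let $\beta_k:=\langle D_k\Psi,\Psi\rangle$. Uniformly for almost every $x$,
\begin{gather}
\E\,(D_ku_\ep,D_lu_\ep)=\La\Re\big(\langle D_k\Psi,D_l\Psi\rangle-\beta_k\bar\beta_l\big)+O(N),\label{mean1}\\
\E\,\frac{W(u_\ep)}{\ep^2}\le CN,\qquad\E\,|Du_\ep|^{3/2}\le CN^{3/4}.\label{mean2}
\end{gather}
\end{lemma}

\begin{proof}
Fix $x$ and write $D_ks=\beta_ks+t_k$. The Gaussian vector $t$ is independent of $s$, and
\[
\E\,t_kt_l=0,\qquad\E\,t_k\bar t_l=G_{kl}:=\langle D_k\Psi,D_l\Psi\rangle-\beta_k\bar\beta_l .
\]
By \eqref{Psi}, both $|\beta|^2$ and $|G|$ are $O(N)$.

On the event $|s|>\eta$, the first formula in \eqref{chain} gives
\[
\E\big[(D_ku_\ep,D_lu_\ep)\,\big|\,s\big]=\Im\beta_k\,\Im\beta_l+\frac{\Re G_{kl}}{2|s|^2}.
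\]
The variable $|s|^2$ is exponentially distributed with mean $1$, so
\[
\E\big[|s|^{-2}\mathbf 1_{|s|>\eta}\big]=\int_{\eta^2}^\infty e^{-\tau}\frac{d\tau}\tau=2\La+O(1).
\]
The event $|s|\le\eta$ has probability at most $\eta^2$. On it, the conditional expectation of $|Du_\ep|^2$ is at most $CN\eta^{-2}$. These facts prove \eqref{mean1}.

Next, $W(u_\ep)$ is bounded, and it vanishes unless $|s|<\eta$. Thus $\E\,W(u_\ep)\le C\eta^2=C\ep^2N$. The last estimate follows from $|Du_\ep|\le|\beta|+|t|/|s|$ and $\E|s|^{-3/2}<\infty$.
\end{proof}

\subsection{Wave packets with prescribed stress}

\begin{lemma}\label{L.packet}
Let $A_\ep$, $J$ and $S$ be as in Theorem \ref{main}(b), and fix $\delta>0$. There exist $R>0$ and, for small $\ep$, maps $\Psi$ into $\mathcal H=L^2(\R^n)$ that satisfy \eqref{Psi} and the following, uniformly on $\bar\Om$:
\begin{enumerate}
\item[(i)] $\beta=o(\sqrt N)$, and $\big|N^{-1}\Re\langle D_k\Psi,D_l\Psi\rangle-S_{kl}\big|\le3\delta$ for all $k,l$;
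\item[(ii)] $\Psi(x)$ and $D\Psi(x)$ are supported in the ball of radius $RN^{-1/2}$ about $x$;
\item[(iii)] $1-|\langle\Psi(x),\Psi(x')\rangle|^2\ge cN|x-x'|^2$ whenever $|x-x'|\le2RN^{-1/2}$.
\end{enumerate}
The constants here and in \eqref{Psi} may depend on $\delta$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the profile.} Let $P:=(S+\delta\,\mathrm{Id})^{1/2}$ and $\tilde J:=P^{-1}JP^{-1}$. By \eqref{key} we have $\mathrm{Id}\pm i\tilde J>0$, so the skew matrix $\tilde J$ has operator norm less than $1$. Set
\[
Q:=(\mathrm{Id}-\tilde J^T\tilde J)^{1/2},\qquad K:=P(\mathrm{Id}+Q)P>0 .
\]
Since $Q$ commutes with $\tilde J$, we have $\tilde J(\mathrm{Id}+Q)^{-1}\tilde J^T=\mathrm{Id}-Q$. Hence
\[
\tfrac12\big(K+JK^{-1}J^T\big)=P^2=S+\delta\,\mathrm{Id}.
\]

For a real function $\psi(x,\zeta)$, define
\[
\Sigma_\psi(x):=\int_{\R^n}\nabla_\zeta\psi\otimes\nabla_\zeta\psi+\big(J(x)\zeta\otimes J(x)\zeta\big)\psi^2\,d\zeta .
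\]
Take for $\psi$ the function $e^{-\zeta\cdot K(x)\zeta/2}$, normalized in $L^2(d\zeta)$. Then $\int\zeta\otimes\zeta\,\psi^2\,d\zeta=\frac12K^{-1}$, and therefore $\Sigma_\psi=\frac12(K+JK^{-1}J^T)=S+\delta\,\mathrm{Id}$.

Now approximate $K$ uniformly by a smooth positive definite field, multiply by a radial cutoff at a large radius $R$, and normalize again. This gives a smooth real function $\psi$ that is even in $\zeta$, is supported in $|\zeta|<R$, and satisfies
\[
\int\psi(x,\zeta)^2\,d\zeta=1,\qquad|(\Sigma_\psi-S)_{kl}|\le2\delta\qquad\text{on }\bar\Om .
\]

\textbf{Step 2: the packets.} Define
\[
\Psi(x)(z):=N^{n/4}\,\psi(x,\zeta)\,e^{i\vartheta(x,z)},\qquad\zeta=\sqrt N(x-z),\qquad\vartheta(x,z):=\int_{[z,x]}A_\ep .
\]
For small $\ep$, the segments involved lie in the neighborhood where $A_\ep$ is defined. Clearly $\|\Psi(x)\|=1$ and (ii) holds.

Write $F=dA_\ep$. Differentiating the line integral gives
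\[
\partial_{x_k}\vartheta-(A_\ep)_k(x)=\int_0^1t\sum_lF_{kl}\big(z+t(x-z)\big)(x-z)_l\,dt=\sqrt N\big((J(x)\zeta)_k+o(1)\big),
\]
uniformly for $|\zeta|\le R$. It follows that
\[
D_k\Psi(x)(z)=N^{n/4}\sqrt N\,e^{i\vartheta}\Big(\partial_{\zeta_k}\psi+i(J(x)\zeta)_k\psi+o(1)\mathbf 1_{|\zeta|\le R}\Big).
\]
This proves \eqref{Psi} and $N^{-1}\Re\langle D_k\Psi,D_l\Psi\rangle=(\Sigma_\psi)_{kl}+o(1)$. Since $\psi$ is even in $\zeta$, it also gives $\beta=o(\sqrt N)$. Thus (i) holds.

\textbf{Step 3: proof of (iii).} Let $a=|\Psi(x)|$ and $a'=|\Psi(x')|$, regarded as functions of $z$. Then
\[
1-|\langle\Psi(x),\Psi(x')\rangle|^2\ \ge\ 1-\int aa'\,dz\ =\ \tfrac12\|a-a'\|_{L^2}^2 .
\]
Because $\psi$ is even, the probability densities $a^2$ and $a'^2$ have barycenters $x$ and $x'$. Both are supported within distance $3RN^{-1/2}$ of $x'$. Hence
\[
|x-x'|=\Big|\int(z-x')(a^2-a'^2)\,dz\Big|\le6RN^{-1/2}\|a-a'\|_{L^2}.
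\]
The last two displays imply (iii).
\end{proof}

\subsection{Constructing a recovery sequence}

We next show that the stress of the random map is close to its mean.

\begin{lemma}\label{L.var}
Let $u_\ep$ be given by \eqref{random}, with $\Psi$ from Lemma \ref{L.packet}. Then for every $\phi\in C(\bar\Om)$,
\[
\operatorname{Var}\int_\Om\phi\,(T_\ep)_{kl}\le CN^{-n/2}.
\]
\end{lemma}

\begin{proof}
If $|x-x'|>2RN^{-1/2}$, then $T_\ep(x)$ and $T_\ep(x')$ are independent, by (ii).

Suppose that $0<|x-x'|\le2RN^{-1/2}$, and let $\sigma^2:=1-|\langle\Psi(x),\Psi(x')\rangle|^2$. We can write
\[
s(x)=\xi,\qquad s(x')=b\xi+\sigma\xi',
\]
where $|b|\le1$, and $\xi,\xi'$ are independent standard complex Gaussians. Each component of $Ds(x)$ or $Ds(x')$ is a linear combination of $\xi$ and $\xi'$ with coefficients $O(\sqrt N)$, plus a Gaussian of variance $O(N)$ independent of $(\xi,\xi')$. So \eqref{chain} gives
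\[
\E\,|T_\ep(x)|\,|T_\ep(x')|\le\frac C{\La^2}\iint_{\C^2}\frac{p(\xi)\,p(\xi')\,d\xi'\,d\xi}{\max\{|\xi|,\eta\}^2\,\max\{|b\xi+\sigma\xi'|,\eta\}^2},
\]
where $p(\xi)=(1+|\xi|^4)e^{-|\xi|^2}$.

The function $p$ is bounded and integrable. Hence
\[
\int_\C\frac{p(\xi')\,d\xi'}{\max\{|\xi'-\xi_0|,\eta\}^2}\le C\La\qquad\text{for every }\xi_0\in\C .
\]
Since $\sigma\le1$, the $\xi'$-integral above is at most $C\La\sigma^{-2}$. The $\xi$-integral then contributes another factor $C\La$.

We also have $\E|T_\ep|\le C$, by \eqref{mean1}. Using (iii), we conclude that the covariance of $(T_\ep)_{kl}(x)$ and $(T_\ep)_{kl}(x')$ is at most $C(N|x-x'|^2)^{-1}$ in absolute value. Since $n\ge3$, the integral of this bound over $|x-x'|\le2RN^{-1/2}$ is at most $CN^{-n/2}$.
\end{proof}

\begin{proof}[Proof of part (b) of Theorem \ref{main}]
Fix $\delta>0$ and finitely many $\phi\in C(\bar\Om)$. We use Lemmas \ref{L.mean}--\ref{L.var} with the inequalities of Chebyshev and Markov, and we recall that $N,\La\to\infty$. With probability tending to $1$, the map \eqref{random} satisfies
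\[
\Big|\int_\Om\phi\,(T_\ep-S)_{kl}\Big|\le4\delta|\Om|\,\|\phi\|_\infty
\]
for all the chosen $\phi$ and all $k,l$, as well as
\[
\int_\Om\frac{W(u_\ep)}{\ep^2}\le\delta N\La,\qquad\|Du_\ep\|_{L^{3/2}}\le\delta\min\{N,\sqrt{N\La}\}.
\]
For each small $\ep$ we choose one such realization.

Now let $\delta\to0$, while the finite set exhausts a countable dense subset of $C(\bar\Om)$ containing $\phi=1$. A diagonal argument gives \eqref{upper2}, and \eqref{upper1} for $\phi$ in this subset. The choice $\phi=1$ shows that $T_\ep$ is bounded in $L^1$. So \eqref{upper1} holds for all $\phi$.
\end{proof}

\section{The proof of Theorem \ref{T1}}\label{S6}

In regimes $(S_1)$ and $(S_2)$ we take $N=g_\ep/\logeps$. Then $1\ll N\le\logeps$, so \eqref{scaling} holds and $N\La/g_\ep\to1$.

\textbf{Step 1: lower bounds.} To prove (a), we may pass to a subsequence that realizes the lower limit, and assume that $E_\ep(u_\ep)\le Cg_\ep$. In regime $(S_3)$, inequality \eqref{liminf} follows from $|ju|\le|u|\,|du|$ and weak lower semicontinuity.

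In the other two regimes we apply Theorem \ref{main}(a) with $A_\ep=0$, so that $J_\ep=Ju_\ep/N$. This gives \eqref{liminf}, and also the necessity of $S+iJ\ge0$ in (c). The last assertion of (c) follows from Theorem \ref{main}(c), applied to every subsequence.

\textbf{Step 2: smooth data.} Let $k\in\{1,2\}$, and suppose that $J=d\omega$, $v$ and $S$ are smooth data of the kind produced by Lemma \ref{L.smooth}. Set
\[
A_\ep:=2N\omega+\sqrt{g_\ep}\,v\quad\text{if }k=1,\qquad A_\ep:=Nv\quad\text{if }k=2 .
\]
In both cases $dA_\ep=2NJ$, and $A_\ep/\sqrt{g_\ep}\to v$ uniformly.

Let $u_\ep$ be given by Theorem \ref{main}(b). Since $du_\ep=Du_\ep+iA_\ep u_\ep$, we have
\begin{gather*}
ju_\ep=j_\ep+|u_\ep|^2A_\ep,\\
\big((\partial_lu_\ep,\partial_mu_\ep)\big)_{l,m}=N\La\,T_\ep+A_\ep\otimes j_\ep+j_\ep\otimes A_\ep+|u_\ep|^2A_\ep\otimes A_\ep .
\end{gather*}
By \eqref{upper2}, the forms $j_\ep$ and $y_\ep$ are $o(\sqrt{g_\ep})$ in $L^{3/2}$. By \eqref{upper1}, $\|1-|u_\ep|^2\|_{L^2}\le C\ep\sqrt{g_\ep}\to0$. These facts imply \eqref{stressconv} and
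\begin{equation}\label{limE}
\frac{E_\ep(u_\ep)}{g_\ep}\to\frac12\tr S(\Om)+\frac12\|v\|_{L^2}^2 .
\end{equation}
They also show that $ju_\ep/(|u_\ep|\sqrt{g_\ep})\to v$ in $L^{3/2}$. This sequence is bounded in $L^2$, so it converges weakly there.

For the vorticity, we write
\[
\frac{Ju_\ep}N-J=\frac1{2N}\,d\big(j_\ep-(1-|u_\ep|^2)A_\ep\big).
\]
The form in parentheses has $L^{3/2}$ norm $o(N)+O(\ep g_\ep)=o(N)$. Since $\frac n{n-1}\le\frac32$, this proves \eqref{conv}.

\textbf{Step 3: general data.} All the convergences involved are metrizable on sets of bounded normalized energy. Lemma \ref{L.smooth} and a diagonal argument therefore extend \eqref{conv}, \eqref{stressconv} and \eqref{limE} to every $(J,v)\in\calA_k$ and every finite measure $S$ with $S+iJ\ge0$. This completes the proof of (c). Taking $S=[J]$ proves (b) for $k=1,2$.

\textbf{Step 4: regime $(S_3)$.} By density we may assume that $v\in C_c^\infty(\Om)$. Take $N=\sqrt{g_\ep}$ and $A_\ep=Nv$, and apply Theorem \ref{main}(b) to the pair $\frac12dv$, $[\frac12dv]$. Now $N\La=o(g_\ep)$. The identities of Step 2 give the first convergence in \eqref{conv}, together with $E_\ep(u_\ep)/g_\ep\to\frac12\|v\|_{L^2}^2$. \qed

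\section{The proof of Theorem \ref{T2}}\label{S7}

\textbf{Step 1: upper bound.} Fix a smooth $1$-form $w$, with $w=0$ if $\lambda=\infty$. Let $D=\nabla-iNw$. This connection has curvature $2NJ$, where $J=\frac12(B+dw)$. Let $S=[J]$, computed with the metric of $M$. Then $S+iJ\ge0$ in any coordinates, by \eqref{XY}.

Cover $M$ by finitely many coordinate balls on which $\mathcal L$ is trivial. Choose smooth functions $\chi_\alpha$ supported in these balls, with $\sum\chi_\alpha^2=1$. For fixed $\delta>0$, Lemma \ref{L.packet} provides a map $\Psi_\alpha$ on each ball. Then
\[
\Psi:=\bigoplus_\alpha\chi_\alpha\Psi_\alpha
\]
is a section of $\mathcal L^{\otimes N}\otimes\bigoplus_\alpha L^2(\R^n)$. It satisfies \eqref{Psi}, and
\[
\|D\Psi\|^2=\sum_\alpha\chi_\alpha^2\|D\Psi_\alpha\|^2+O(\sqrt N)\le N\big(\tr S+C\delta+o(1)\big),
\]
with $C$ independent of $\delta$.

Formula \eqref{random} now defines a random section $u_\ep$. Lemma \ref{L.mean} is a pointwise statement, so it applies to this section. Since $|u_\ep|\le1$, we have
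\[
|\nabla u_\ep|^2\le|Du_\ep|^2+2N|w|\,|Du_\ep|+N^2|w|^2 .
\]
Taking expectations, we find
\[
m_\ep\le N\La\big(\|J\|+C\delta+o(1)\big)+O\big(N^{3/2}\|w\|_\infty\big)+\frac{N^2}2\|w\|_{L^2}^2 .
\]
If $\lambda<\infty$, then $N^{3/2}=o(N\La)$. If $\lambda=\infty$, the last two terms vanish. Letting $\ep\to0$ and then $\delta\to0$ gives the upper bound in \eqref{bundle}.

\textbf{Step 2: lower bound.} Let $u_\ep$ be sections with energy at most $m_\ep+1$, and pass to a subsequence that realizes the lower limit in \eqref{bundle}. By Step 1, \eqref{bounds} holds in each coordinate ball, with $A_\ep=NA$. The tensors $y_\ep$, $T_\ep$ and
\[
2J_\ep=B+d(j_\ep/N)
\]
are globally defined. Theorem \ref{main}(a) gives subsequential limits $v$, $J$ and $S$ on $M$, with $S+iJ\ge0$. Applying Lemma \ref{L.alg} in an orthonormal frame, we get
\[
\liminf_{\ep\to0}\frac{m_\ep}{N\La}\ge\|J\|+\frac12\|v\|_{L^2}^2 .
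\]

Suppose that $\lambda>0$. By \eqref{jy}, $j_\ep/N$ converges as a distribution to $w:=\lambda^{-1/2}v$, which is $0$ if $\lambda=\infty$. So $2J=B+dw$. This finishes the proof for $\lambda=\infty$. For $0<\lambda<\infty$ we have obtained the lower bound $\frac12(\|B+dw\|+\lambda\|w\|_{L^2}^2)$, with $w\in L^2$.

If $\lambda=0$, then $2J-B$ is a limit of exact forms. By the Hodge decomposition it equals $dw$ for some distribution $w$, and we have the lower bound $\frac12\|B+dw\|$.

It remains to replace $w$ by smooth forms. De Rham's regularizing operators $\mathcal R_\delta$ \cite[\S15]{dR} are averages of pull-backs by diffeomorphisms that tend smoothly to the identity as $\delta\to0$. They commute with $d$ and map distributions to smooth forms. They increase the mass and the $L^2$ norm by at most a factor $1+o(1)$, and $\mathcal R_\delta B\to B$ uniformly. Hence
\[
\limsup_{\delta\to0}\|B+d\mathcal R_\delta w\|\le\|B+dw\|,
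\]
and $\limsup_{\delta\to0}\|\mathcal R_\delta w\|_{L^2}\le\|w\|_{L^2}$ when $w\in L^2$. This completes the proof. \qed

\begin{proof}[Proof of Corollary \ref{C1}]
For the upper bound, apply Theorem \ref{main}(b) with $A_\ep=NA_0$, $J=B/2$ and $S=[J]$.

For the lower bound, let $(u_\ep,A_\ep)$ be within $1$ of the infimum. Since $\La\ll N$, the upper bound gives
\[
\|dA_\ep-NB\|_{L^2}+\|j_\ep\|_{L^1}\le C\sqrt{N\La}=o(N).
\]
Thus \eqref{bounds} holds and $J_\ep\to B/2$ in $\mathcal D'$. The conclusion follows from \eqref{lower}.
\end{proof}

\end{document}
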